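\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\on}{\operatorname}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\tr}{\on{tr}}
\newcommand{\lev}{\on{lev}}
\newcommand{\GFuk}{\on{Fuk}^{\#}}
\newcommand{\fsl}{\mathfrak{sl}}
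\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title{Khovanov-Rozansky homology and Floer field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $r\ge 2$ and with mod two coefficients, a spectral sequence from the $\fsl_r$ Khovanov-Rozansky homology of a link to its Lagrangian Floer cohomology in moduli spaces of flat $SU(r)$-bundles. The main step is an action of the categorified quantum group on the Floer theory of these moduli spaces, which computes the Floer cohomology of planar webs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we relate the Floer field theory for tangles of Wehrheim-Woodward \cite{ww} to the link homologies of Khovanov-Rozansky \cite{kr}. A relation between $\fsl_r$ link homology and the Floer theory of flat $SU(r)$-bundles has long been expected; see Kronheimer-Mrowka \cite{km:knot}, Lobb-Zentner \cite{lz} and Wang \cite{wang}. The model is the spectral sequence from Khovanov homology to $SU(2)$ instanton homology in \cite{km:unknot}. On the symplectic side, Wehrheim-Woodward \cite{ww:ex} proved in every rank an exact triangle of the same shape as that of Khovanov-Rozansky. What has been missing is a computation of the Floer cohomology of the planar graphs that the triangle produces, and of the maps between these groups. We carry out this computation.

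We recall the invariant. Let $K\subset S^3$ be an oriented link whose components are colored by integers $k\in\{1,\dots,r-1\}$. The color $k$ stands for the conjugacy class with label $\omega_k/2$, where $\omega_k$ is the $k$-th fundamental coweight. Write $K$ as the closure of a braid $\beta$ on $n$ strands. The moduli space of flat bundles on a sphere with $2n$ markings, together with $r+1$ auxiliary markings of color one, is a compact monotone symplectic manifold. A system of nested cups defines a Lagrangian $L$ in it, and
\[ HF_r(K):=HF(L,\beta L) \]
is an invariant of the colored link \cite[Theorem 3.25, Section 5.1]{ww}. We use coefficients in $\F=\Z/2$. Let $KR_r(K)$ be the $\fsl_r$ homology of $K$ over $\F$, where the color $k$ now stands for the representation $\Lambda^k\C^r$. Its definition is recalled in Section \ref{ss:kr}.

\begin{theorem}\label{thm:main} {\rm (Spectral sequence from Khovanov-Rozansky homology)}
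Let $r\ge2$ and let $K\subset S^3$ be an oriented link.
\begin{enumerate}
\item If all components have color one, there is a spectral sequence that starts with $KR_r(K)$ and converges to $HF_r(K)$.
\item If $K$ is the closure of a braid with strands colored $k_1,\dots,k_n$, the same holds after replacing both groups by the direct sum of $k_1!\cdots k_n!$ copies.
\end{enumerate}
In particular $\dim HF_r(K)\le\dim KR_r(K)$ for every colored link.
\end{theorem}

There are two obstacles to computing the first page of a cube of resolutions. The Lagrangian intersections attached to planar graphs are singular in general, so that Morse-Bott methods do not apply to them. Also, the minimal Maslov number is two, so the Floer groups have no integer grading to play the role of the quantum grading. We replace the grading by a filtration, given by the difference between index and action. We avoid the singular intersections by proving the relations between graphs at the level of Lagrangian correspondences. The only Floer groups that we compute directly are those of a single embedded Lagrangian with itself.

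The outcome is a version of categorical skew Howe duality. For a tuple $\lambda=(\lambda_1,\dots,\lambda_m)$ of integers in $[0,r]$ with sum $rn$, let $M_\lambda$ be the moduli space for a sphere with markings of these colors and the auxiliary markings. Moving one unit of color between adjacent markings defines generalized Lagrangian correspondences $E_i,F_i$. Their compositions, and those of their analogues moving several units, are drawn as ladder-shaped webs.

\begin{theorem}\label{thm:howe} {\rm (Skew Howe duality for moduli spaces of flat bundles)}
The assignment of $M_\lambda$ to $\lambda$, and of $E_i,F_i$ to the generators with the same names, extends to a two-functor from the Khovanov-Lauda two-category $\cU(\fsl_m)$ over $\F$ to the two-category of Lagrangian correspondences and Floer cohomology classes. The Floer cohomology of a closed ladder web has a filtration whose Poincar\'e polynomial is the $\fsl_r$ evaluation of the web in the sense of Murakami-Ohtsuki-Yamada \cite{moy}.
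\end{theorem}

\begin{remark}
We comment on earlier work. To our knowledge Theorem \ref{thm:main} is new even for $r=2$. That case is expected to follow from \cite{km:unknot} and an Atiyah-Floer isomorphism for links, which is stated as a conjecture by Daemi-Scaduto \cite{ds}. We prove nothing here about instanton homology, or about other coefficient rings. Hedden-Herald-Hogancamp-Kirk \cite{hhhk} relate Khovanov homology to the Fukaya category of the pillowcase. Lobb-Zentner \cite{lz} and Grant \cite{grant} showed that the Euler characteristic of the representation variety of a web is its evaluation at $q=1$.

There is a parallel theory in exact symplectic manifolds, due to Seidel-Smith \cite{ss} and Manolescu \cite{man}; see also Alishahi-Hendricks-Mak \cite{ahm}. In rank two, Rezazadegan \cite{rez} studied its cube of resolutions using quilts, and Abouzaid-Smith \cite{as} identified it with Khovanov homology in characteristic zero. Quiver Hecke algebras appear in the Floer theory of Coulomb branches in \cite{adlsz}.

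Several of our tools come from elsewhere. Cube spectral sequences go back to Ozsv\'ath-Szab\'o \cite{os}. The approach to link homology by skew Howe duality is due to Cautis-Kamnitzer-Licata \cite{ckl}, Cautis \cite{clasp}, Lauda-Queffelec-Rose \cite{lqr} and Queffelec-Rose \cite{qr}. We rely on the rigidity theorem of Cautis \cite{rigid}, who proposed it as a means of comparing link homologies. Our filtration extends that of Oh \cite{oh}, and is analogous to the quantum filtration of \cite{km:filt}.
\end{remark}

The paper is organized as follows. Section \ref{sec:filt} constructs the filtration. Section \ref{sec:mod} describes the correspondences that merge markings, and Section \ref{sec:rel} proves that they satisfy the web relations. The two-functor is obtained in Section \ref{sec:act} and the spectral sequence in Section \ref{sec:ss}.

\section{Filtered quilted Floer theory}\label{sec:filt}

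In this section we recall the two-category of Lagrangian correspondences and filter its spaces of two-morphisms. Cohomology has coefficients in $\F$ unless we say otherwise.

\subsection{The Floer two-category}

\begin{definition} Fix $\tau>0$.
\begin{enumerate}
\item {\rm (Spaces)} A {\em space} is a closed, connected, simply connected symplectic manifold $M$ with $[\omega]=\tau c_1(M)$. We write $\delta_M$ for its complex dimension. The empty manifold is allowed as a zero object.
\item {\rm (Words)} A {\em correspondence} from $M$ to $M'$ is a closed, connected, simply connected Lagrangian in $M^-\times M'$. It is monotone and orientable. A {\em word} $X:M\to M'$ is a composable sequence of correspondences, written from right to left. Its transpose is $X^t$. The empty word $\one_M$ is isomorphic to the diagonal. We identify symplectomorphisms with their graphs.
\item {\rm (Two-morphisms)} For $X,Y:M\to M'$ let $\Hom(X,Y)$ be the quilted Floer cohomology $HF(X,Y)$ if the total disk invariants of $X,Y$ agree in $\F$, and zero otherwise.
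\end{enumerate}
\end{definition}

We use the following properties of quilt invariants from \cite{ww:quilts,ww:func,ww:isom}, in the form allowing Maslov index two disks given in \cite[Section 4]{ww}. Over $\F$ no relative spin structures are needed.
\begin{itemize}
\item[(F1)] Spaces, words and two-morphisms form a two-category $\cF$. Its compositions are quilt invariants. Quilt invariants are unchanged by deformation of the quilt and are compatible with gluing.
\item[(F2)] The groups $\Hom(\one_M,X^tX)$, $\Hom(X^tX,\one_M)$ and $\End(X)$ are the Floer cohomology of the same cyclic word. The identity of $X$ thus gives maps $\eta:\one_M\to X^tX$ and $\eps:X^tX\to\one_M$. By (F1) these maps, with their counterparts for $X^t$, make $X^t$ left and right adjoint to $X$.
\item[(F3)] Capping off an end gives a trace $\tr:\End(X)\to\F$. By (F1),
\[ \tr(fg)=\tr(gf),\qquad \tr\bigl(\eps\circ(X^tf)\circ\eta\bigr)=\tr(f). \]
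The pairing $\tr(fg)$ is the perfect pairing that identifies $CF(Y,X)$ with the dual complex of $CF(X,Y)$.
\item[(F4)] If the geometric composition $\Lambda''$ of correspondences $\Lambda,\Lambda'$ is transverse, embedded and simply connected, then $\Lambda'\Lambda\cong\Lambda''$. The isomorphism and its inverse correspond to the identity of $\Lambda''$ under the isomorphisms of complexes given by shrinking a strip.
\end{itemize}

\subsection{The index-action filtration}

For each space $M$ choose a unitary connection on $(\det_\C TM)^{\otimes2}$ with Chern form $2\omega/\tau$. The corresponding bundle on $M^-\times M'$ is flat over a correspondence $\Lambda$, and so has a parallel unit section there. The squared volume element of $T\Lambda$ is $\exp(2\pi i\vartheta_\Lambda)$ times this section, for some function $\vartheta_\Lambda:\Lambda\to\R$. We fix such functions, and use $-\vartheta_\Lambda$ for $\Lambda^t$.

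A generator $x$ of a quilted Floer complex is a tuple of chords $x_j$ of Hamiltonians $H_j$. The index of a generator for graded Lagrangians \cite{seidel} is computed from the values of the phase functions at the ends of the chords, and from the change of phase along paths of Lagrangian planes over the chords. We apply the same formula to the functions $\vartheta_\Lambda$, measuring phases over a chord by parallel transport. The result is a real number. We subtract half the sum of the complex dimensions of the spaces involved, so that it changes sign under transposition. Finally we add $\pm(2/\tau)\sum_j\int H_j(x_j)$, with the sign that converts area to topological energy below, and denote the result by $|x|$.

For a map $u$ from a quilted surface, with topological energy $E(u)$,
\begin{equation}\label{eq:index}
\on{ind}(u)=\sum_{\rm out}|x|-\sum_{\rm in}|x|+\frac2\tau E(u)+\sum_P\delta_P\Bigl(\chi(P)-\frac{e_P}2\Bigr).
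\end{equation}
Here $P$ ranges over the patches, $\delta_P$ is the complex dimension of the target of $P$, and $e_P$ is its number of strip-like ends. Indeed, trivialize the pull-back of $(\det TM)^{\otimes 2}$ over each patch. If phases are measured in these trivializations, the degree formula of \cite{ww:quilts} gives \eqref{eq:index} without the energy term. The total discrepancy between the trivializations and parallel transport around the boundaries of the patches is the integral of the Chern form, which is $2/\tau$ times the area.

If $u$ is a perturbed holomorphic quilt, then $E(u)$ is bounded below by a curvature term that can be made to tend to zero with the Hamiltonians. So quilts of index zero satisfy
\begin{equation}\label{eq:est}
\sum_{\rm out}|x|\le\sum_{\rm in}|x|-\sum_P\delta_P\Bigl(\chi(P)-\frac{e_P}2\Bigr)+o(1).
\end{equation}

\begin{definition} {\rm (Level)}
Let $X,Y:M\to M'$. The {\em degree} of a generator $x$ of $CF(X,Y)$ is $|x|+(\delta_M+\delta_{M'})/2$. For $f\in\Hom(X,Y)$ consider the least $d$ such that $f$ is represented by a sum of generators of degree at most $d$. The {\em level} $\lev(f)$ is the limit of this number as the Hamiltonians tend to zero. The limit exists by \eqref{eq:est} for continuation maps, and is finite if $f\neq0$. Let $\Hom^{\le d}(X,Y)$ be the subspace of classes of level at most $d$, and let $\Hom^*(X,Y)$ be the associated $\R$-graded vector space.
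\end{definition}

\begin{proposition}\label{prop:filt} {\rm (Properties of the filtration)} Let $X,Y:M\to M'$.
\begin{enumerate}
\item\label{fa} The level is subadditive under both compositions. Identities have level at most zero, and the maps $\eta,\eps$ of {\rm (F2)} have level at most $(\delta_M-\delta_{M'})/2$.
\item\label{fb} The trace induces a perfect pairing between $\Hom^d(X,Y)$ and $\Hom^{d'}(Y,X)$ whenever $d+d'=\delta_M+\delta_{M'}$.
\item\label{fc} The two isomorphisms in {\rm (F4)} have levels at most $a$ and $-a$, for some $a\in\R$.
\item\label{fd} Suppose that $M$, $M'$ and a correspondence $\Lambda:M\to M'$ have no odd cohomology. Then $\End^*(\Lambda)=H^*(\Lambda)$ and $\End^*(\one_M)=H^*(M)$ as graded algebras. The actions of $\End^*(\one_M)$ and $\End^*(\one_{M'})$ on $\End^*(\Lambda)$ are by pull-back. The map $f\mapsto\eps\circ(\Lambda^tf)\circ\eta$ is the push-forward $H^*(\Lambda)\to H^*(M)$.
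\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{fa} Apply \eqref{eq:est}, to which strips contribute nothing. Apart from strips, the quilt for vertical composition has two triangular patches, mapping to $M$ and $M'$. The quilt for horizontal composition has one patch with four ends, mapping to the middle space. The quilt for the identity has two patches with one end each. The bound for $\eta,\eps$ comes from the change in the normalization of the degree.

\eqref{fb} The complexes $CF(X,Y)$ and $CF(Y,X)$ have dual bases whose degrees add to $\delta_M+\delta_{M'}$. Hence the annihilator of the classes representable in degrees at most $d$ consists of the classes representable in degrees less than $d'$. The Floer groups are finite sets, so the resulting relation between levels passes to the limit.

\eqref{fc} By simple connectivity any two generators of $CF(\Lambda'',\Lambda'')$ are joined by a strip, not necessarily holomorphic. It lifts to a quilt for $(\Lambda'\Lambda,\Lambda'')$ of the same index and energy \cite{ww:isom}. By \eqref{eq:index}, the bijection of generators shifts all degrees by one constant $a$. For the dual complexes it shifts degrees by $-a$.

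\eqref{fd} The comparison maps between the Floer complex and the pearl complex of $\Lambda$ \cite{bc:pearl} satisfy \eqref{eq:est}, where critical points have their Morse index as degree. So our filtration is that of the spectral sequence of Oh \cite{oh}. This spectral sequence degenerates, since Maslov indices are even and there is no odd cohomology. The leading terms of the product and of the action of quantum cohomology are the classical ones \cite{bc:pearl}. By \eqref{fb} the traces are given by integration. The last claim now follows from (F3), by pairing both sides with an arbitrary class in $H^*(M)$.
\end{proof}

\subsection{Direct summands}

\begin{definition} {\rm (Filtered and graded two-categories)}
The two-categories $\cK$ and $\cG$ have spaces as objects and formal shifts $X\sh a$ of words, $a\in\R$, as one-morphisms. The two-morphisms from $X\sh a$ to $Y\sh b$ are $\Hom^{\le b-a}(X,Y)$ in $\cK$, and $\Hom^{b-a}(X,Y)$ in $\cG$. We enlarge $\cF,\cK,\cG$ by adding finite direct sums and direct summands. For a Laurent polynomial $g=\sum g_aq^a$ with non-negative integer coefficients, $gX$ means $\bigoplus X\sh a^{\oplus g_a}$.
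\end{definition}

There are two-functors $\cF\leftarrow\cK\to\cG$. The second is surjective on two-morphisms. Its kernel on each endomorphism algebra is nilpotent, since the level takes finitely many values. So isomorphisms and direct sum decompositions in $\cG$ lift to $\cK$, and then hold in $\cF$. All spaces of two-morphisms are finite-dimensional, so the Krull-Schmidt theorem holds. A non-zero one-morphism of $\cG$ is not isomorphic to a non-trivial shift of itself. Hence the split Grothendieck groups of $\cG$ are free modules over $\Z[q^a:a\in\R]$, and one-morphisms with equal classes are isomorphic.

\begin{lemma}\label{lem:split} {\rm (Splitting criterion)}
Suppose that homogeneous elements $f_1,\dots,f_c\in\Hom^*(X,Y)$ are linearly independent over $\End^*(X)$. Then $\bigoplus_jX\sh{-\deg f_j}$ is a direct summand of $Y$ in $\cG$.
\end{lemma}

\begin{proof}
Extend the functional $\sum_jf_ja_j\mapsto\tr(a_i)$ to a homogeneous functional on $\Hom^*(X,Y)$. By Proposition \ref{prop:filt} \eqref{fb} it is the pairing with some homogeneous $g_i:Y\to X$. Then $\tr(g_if_ja)$ equals $\tr(a)$ for $i=j$ and zero otherwise, for every $a$. So $(g_if_j)$ is the identity matrix.
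\end{proof}

\section{Correspondences for merging markings}\label{sec:mod}

In this section we collect the geometry needed later. For the colors one and two, the correspondences are those attached to trivalent vertices in \cite[Section 6]{ww}.

\subsection{Moduli spaces}

Let $\zeta=\exp(-\pi i/r)$, and write $P_W$ for the orthogonal projection onto a subspace $W\subset\C^r$. For $0\le k\le r$ put
\[ \cC_k=\{\zeta^k(I-2P_W)\mid\dim W=k\}\subset SU(r). \]
For $0<k<r$ this is the conjugacy class with label $\omega_k/2$. We have $\cC_0=\cC_r=\{I\}$ and $\cC_k^{-1}=\cC_{r-k}$. The elements attached to orthogonal subspaces commute, and their product is the element attached to the direct sum.

\begin{definition} Fix $n\ge1$ and put $N=rn$. Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be a tuple of integers with sum $N$.
\begin{enumerate}
\item {\rm (Moduli spaces)} If all $\lambda_j\in[0,r]$, let $M_\lambda$ be the quotient by conjugation of the set of tuples in
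\[ \cC_{\lambda_1}\times\dots\times\cC_{\lambda_m}\times\cC_1^{r+1} \]
with product $I$. Otherwise let $M_\lambda=\emptyset$. We write $\one_\lambda$, $\delta_\lambda$, $A_\lambda$ for $\one_{M_\lambda}$, $\delta_{M_\lambda}$, $H^*(M_\lambda)$. Entries equal to zero may be inserted or deleted.
\item {\rm (Tautological bundles)} Let $\ell_*$ be the line attached to the last auxiliary marking, and $W_j$ the subspace attached to the $j$-th entry of $\lambda$. The bundle $W_j\otimes\ell_*^{-1}$ descends to $M_\lambda$, where we denote it again by $W_j$.
\end{enumerate}
\end{definition}

The sum of all colors is $1$ modulo $r$, so the labels are admissible in the sense of \cite[Proposition 3.6]{ww}. Thus every tuple with product $I$ has central stabilizer and is a regular point of the product map.

\begin{lemma}\label{lem:space} {\rm (Topology of the moduli spaces)}
If all $\lambda_j\in[0,r]$, then $M_\lambda$ is a non-empty space for $\tau=1/2r$, it has no odd cohomology, and $\delta_\lambda=rN-\sum\lambda_j^2$. If all $\lambda_j\in\{0,r\}$, it is a point.
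\end{lemma}

\begin{proof}
For monotonicity, simple connectivity and the last claim see \cite[Theorem 3.11, proof of Lemma 3.20, Example 5.5]{ww}. The dimension follows from the definition. Repeat the standard basis of $\C^r$ $n$ times and cut the list into consecutive pieces of lengths $\lambda_j$. The spans of the pieces give elements with product $\zeta^{rn}(-I)^n=I$, so $M_\lambda\ne\emptyset$.

For the cohomology we use the diagonal argument of \cite{beauville}. By \cite{ms}, $M=M_\lambda$ is a smooth projective moduli space of stable parabolic bundles on $\P^1$. It has a universal family, normalized by $\ell_*$. The derived direct image to $M\times M$ of the sheaf of parabolic homomorphisms is a two-term complex of vector bundles $V^0\to V^1$, with $\on{rk}V^1-\on{rk}V^0=\delta_M-1$. Its degeneracy locus is the diagonal, which has the expected codimension. By the Porteous formula the class of the diagonal is $c_{\delta_M}(V^1-V^0)$. Since $K^0(M\times\P^1)=K^0(M)\otimes K^0(\P^1)$, the class $V^1-V^0$ is a sum of external products. So the class of the diagonal is $\sum a_i\times b_i$ with $a_i,b_i$ of even degree, and the $b_i$ span $H^*(M)$.
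\end{proof}

\subsection{Merges and splits}

Suppose that $\nu$ {\em refines} $\lambda$. This means that $\nu$ has non-negative entries and is divided into consecutive groups whose sums are the entries of $\lambda$. Let $C_\nu^\lambda\subset M_\nu$ be the locus where the subspaces in each group are mutually orthogonal. Taking direct sums defines a map $C_\nu^\lambda\to M_\lambda$. It is a fiber bundle whose fiber is a product of partial flag varieties. In particular $C_\nu^\lambda$ is simply connected and has no odd cohomology, and $H^*(C_\nu^\lambda)$ is a free $A_\lambda$-module, generated as an $A_\lambda$-algebra by tautological Chern classes.

\begin{lemma}\label{lem:merge} {\rm (Merges)}
The locus $C_\nu^\lambda$ is the transverse zero set of the section of $\bigoplus\Hom(W_i,W_j)$ given by orthogonal projection, where the sum is over pairs $i<j$ in the same group. Its image in $M_\nu^-\times M_\lambda$ is a correspondence.
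\end{lemma}

\begin{proof}
On the product of conjugacy classes the section is transverse. On its zero set, the product map factors through a submersion onto the product of conjugacy classes for $\lambda$. So the zero set is transverse to the identity level set, which proves the first claim.

The orthogonal tuples in one group form a single $SU(r)$-orbit. The two-form of a quasi-Hamiltonian space is determined along an orbit by the moment map \cite[Definition 2.2]{amm}. On this orbit it is therefore the pull-back of the two-form on the conjugacy class of the product. By the fusion formula of \cite{amm}, the symplectic forms of $M_\nu$ and $M_\lambda$ have the same pull-back to $C_\nu^\lambda$. The codimension of $C_\nu^\lambda$ equals the dimension of its fibers, so it is Lagrangian.
\end{proof}

We call this correspondence the {\em merge} $p_\nu^\lambda:M_\nu\to M_\lambda$. Its transpose is the {\em split} $s_\lambda^\nu:M_\lambda\to M_\nu$.

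\begin{lemma}\label{lem:comp} {\rm (Embedded compositions)} The following compositions are transverse, embedded and simply connected.
\begin{enumerate}
\item\label{ca} The composition $p_\mu^\lambda p_\nu^\mu$, which equals $p_\nu^\lambda$.
\item\label{cb} The composition $s_\lambda^{\mu'}p_\mu^\lambda$, which equals $C_\mu^\lambda\times_{M_\lambda}C_{\mu'}^\lambda$.
\item\label{cc} The composition $p_\nu^{\mu'}s_\mu^\nu$, if $\mu$ and $\mu'$ are obtained from $\nu$ by merges involving disjoint sets of markings. It equals the composition in \eqref{cb}, where $\lambda$ is obtained by performing both merges.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{ca} and \eqref{cb} the correspondence applied first embeds in the source and submerses onto the middle space. In \eqref{cc}, the loci $C_\nu^\mu$ and $C_\nu^{\mu'}$ meet transversally in $C_\nu^\lambda$ by Lemma \ref{lem:merge}. This flag bundle is the fiber product of $C_\mu^\lambda$ and $C_{\mu'}^\lambda$ over $M_\lambda$.
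\end{proof}

We need one composition in which the groups overlap. For $2\le k\le r$ consider tuples that agree except in the following consecutive entries:
\begin{equation}\label{eq:tuples}
\nu=(k-1,1,1),\quad\mu=(k,1),\quad\mu'=(k-1,2),\quad\lambda=(k+1).
\end{equation}
Write $(U,\ell,\ell')$ for the subspaces on $M_\nu$, $(W,\ell')$ for those on $M_\mu$, and $(U,V)$ for those on $M_{\mu'}$. Put $x=c_1(\ell)$ and $y=c_1(\ell')$. We abbreviate
\[ p_1=p_\nu^\mu,\quad p_2=p_\nu^{\mu'},\quad p=p_\mu^\lambda,\quad D=C_\mu^\lambda, \]
and write $s_1,s_2,s$ for the transposes. If $k=r$ then $D$ is empty.

\begin{lemma}\label{lem:rung} {\rm (The rung correspondence)}
The composition $G=p_2s_1:M_\mu\to M_{\mu'}$ is transverse, embedded and simply connected. It has no odd cohomology, and
\[ \dim H^*(G)=(k-1)\dim A_\mu+\dim H^*(D). \]
The classes $1,x,\dots,x^{k-2}\in H^*(G)$ are linearly independent over $A_\mu$.
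\end{lemma}

\begin{proof}
Identify $C_\nu^\mu$ with the bundle $\P(W)$ of lines $\ell\subset W$ over $M_\mu$. Let $\phi$ be the section of $\Hom(W,\ell')$ that cuts out $D$. The fiber product defining $G$ is the zero set of $\phi|_\ell$ on $\P(W)$. Where $\phi\ne0$ this section is transverse along the fibers. Over $D$ it is transverse because $\phi$ is. So the composition is transverse, and hence immersed.

Suppose that two points of the fiber product have the same image in $M_\mu\times M_{\mu'}$. Choose representatives with the same $W,\ell'$ and the same remaining holonomies. Some $h\in SU(r)$ fixes the remaining holonomies and takes the first pair $(U,V)$ to the second. It commutes with $P_U+P_V=P_W+P_{\ell'}$. If $W\perp\ell'$, then $h$ preserves $W\oplus\ell'$ and so stabilizes a tuple for $\lambda$. Otherwise $h$ preserves the $1$-eigenspace $W_0=W\cap\ell'^\perp$. Since $\ell'=V\cap W_0^\perp$ for both points, $h$ preserves $\ell'$, hence also $W$, and so stabilizes a tuple for $\mu$. In either case $h$ is central and the two points agree.

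Over $M_\mu\setminus D$ the manifold $G$ is a $\P^{k-2}$-bundle. Since $D$ has codimension $2k\ge4$, this open set is simply connected. Its complement has codimension two in $G$, so $G$ is simply connected.

The map $\P(W)\setminus G\to M_\mu\setminus D$ is a bundle of affine spaces. Comparing the long exact sequences of the two pairs, and using the Thom isomorphism, gives an exact sequence
\[ \dots\to H^{j-2k}(D)\to H^{j-2}(G)\oplus H^j(M_\mu)\to H^j(\P(W))\to\cdots. \]
The outer terms vanish for odd $j$, which gives the claims on parity and dimension. Finally, the push-forwards $x^j(x+y)$ to $\P(W)$, $0\le j\le k-2$, are independent over $A_\mu$.
\end{proof}

\subsection{Half twists}

Colored braids act by symplectomorphisms between the spaces $M_\lambda$. A half twist exchanges two adjacent holonomies and conjugates one by the other \cite[Remark 3.13]{ww}. Let $\tilde\beta$ be the braid obtained from $\beta$ by replacing each strand with the parallel strands of a refinement. A cabled half twist conjugates all holonomies in one group by the product of the other group. Therefore
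\begin{equation}\label{eq:fork}
\tilde\beta s=s\beta
\end{equation}
as Lagrangian submanifolds, where $s$ denotes the appropriate split on each side.

Now suppose that two adjacent markings of $M=M_\lambda$ have color one. Let $p$ merge them, let $s=p^t$, and let $C\subset M$ be the locus where the two lines are orthogonal. Put $B=sp$. Either half twist $T$ of the two markings acts on $C$ by exchanging the lines, so
\begin{equation}\label{eq:absorb}
Ts=s,\qquad pT=p.
\end{equation}

\begin{theorem}\label{thm:tri} {\rm (Exact triangle, \cite{ww:ex,mw,bc:cob})}
For one of the two half twists $T$ there is an exact triangle
\[ B\to\one_M\to T\to B \]
in the derived Fukaya category of $M^-\times M$ over $\F$. Its maps are homogeneous for the $\Z/2$-gradings defined by orientations.
\end{theorem}

\begin{proof}
By \cite[Section 3]{ww:ex}, a half twist is Hamiltonian isotopic to the fibered Dehn twist along the two-sphere bundle $C$. By Mak-Wu \cite[Theorem 1.1]{mw}, the graph of this twist or of its inverse is Hamiltonian isotopic to the surgery of $B$ and the diagonal along $C$. The trace of the surgery is a Lagrangian cobordism, homotopy equivalent to the union of $B$ and the diagonal. It is therefore simply connected, and so monotone and orientable. The triangle is the one attached to this cobordism by Biran-Cornea \cite{bc:cob}. Its maps count holomorphic curves with oriented Lagrangian boundary conditions, so they are homogeneous.
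\end{proof}

We call the crossing that induces $T$ {\em positive}. The Fukaya category of $M^-\times M$ is a full subcategory of the category $\GFuk(M,M)$ of words \cite{mww}. So for each word $X:M\to M$, applying $\Hom(X,-)$ to the triangle gives a long exact sequence, natural in $X$.

\section{Web relations}\label{sec:rel}

In this section we show that merges and splits satisfy the relations of the $q$-Schur algebra. Isomorphisms are in $\cG$ unless we say otherwise. We write $[k]=(q^k-q^{-k})/(q-q^{-1})$ and $[\lambda]!=\prod_j[\lambda_j]!$.

\subsection{Digons}

We first fix the shifts. Let $p_\lambda$ be the merge from $(1^N)$ to $\lambda$, and let $s_\lambda=p_\lambda^t$. By Lemma \ref{lem:comp} and Proposition \ref{prop:filt} \eqref{fc}, some shift of $p_\nu^\lambda$ satisfies $p_\nu^\lambda p_\nu\cong p_\lambda$. From now on this shift is part of $p_\nu^\lambda$, and the opposite shift is part of $s_\lambda^\nu$. Then
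\[ p_\mu^\lambda p_\nu^\mu\cong p_\nu^\lambda,\qquad s_\mu^\nu s_\lambda^\mu\cong s_\lambda^\nu. \]
Indeed, the first isomorphism holds up to a shift, which is seen to vanish by composing with $p_\nu$. The second follows by taking adjoints.

The next lemma is a Leray-Hirsch theorem for correspondences. For sphere bundles, compare the Gysin sequence of Perutz \cite{perutz}.

\begin{lemma}\label{lem:digon} {\rm (Digon relation)}
If $\nu$ refines $\lambda$, then $p_\nu^\lambda s_\lambda^\nu\cong([\lambda]!/[\nu]!)\one_\lambda$.
\end{lemma}

\begin{proof}
Drop the indices, and let $c$ be the rank of $H^*(C)$ over $A_\lambda$. By Proposition \ref{prop:filt}, $\Hom^*(\one_\lambda,ps)$ is $H^*(C)$, with degrees lowered by the complex dimension of the fiber. It is free over $A_\lambda$ of graded rank $[\lambda]!/[\nu]!$. By Lemma \ref{lem:split} the right-hand side is a summand of $ps$. The groups $\End(ps)$ and $\End(sp)$ belong to the same cyclic word. By Lemma \ref{lem:comp} \eqref{cb} and Proposition \ref{prop:filt} \eqref{fd},
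\[ \dim\End^*(ps)=\dim H^*(C\times_{M_\lambda}C)=c^2\dim A_\lambda. \]
The summand already accounts for this dimension, so its complement is zero.
\end{proof}

In the situation of Lemma \ref{lem:comp} \eqref{cc} we obtain
\begin{equation}\label{eq:far}
p_\nu^{\mu'}s_\mu^\nu\cong s_\lambda^{\mu'}p_\mu^\lambda.
\end{equation}
There is no shift here, since composing either side with $s_\lambda^\mu$ gives $([\lambda]!/[\mu]!)s_\lambda^{\mu'}$.

\subsection{Squares}

We use the notation introduced with \eqref{eq:tuples}.

\begin{lemma}\label{lem:summands} {\rm (Summands of the square)}
There is a decomposition
\[ G^tG\cong[k-1]\one_\mu\oplus sp\oplus Z \]
in which $\Hom^*(\one_\mu,Z)=0$ and $Zs=0$.
\end{lemma}

\begin{proof}
We have $\Hom^*(\one_\mu,G^tG)=H^*(G)$, with the unit in degree $(\delta_\mu-\delta_{\mu'})/2=2-k$. By Lemmas \ref{lem:rung} and \ref{lem:split}, $[k-1]\one_\mu$ is a summand of $G^tG$.

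Suppose that $k<r$, so that $s\ne0$. We show that a shift of $sp$ is also a summand. Put $s'=s_\lambda^{\mu'}$. Then $Gs\cong p_2s_2s'$, and by adjunction
\[ \Hom^*(sp,G^tG)\cong\End^*(Gs) \]
up to a shift. The algebra on the right acts on
\[ H:=\Hom^*(s',p_2s_2s')\cong\End^*(s_2s')=H^*(C_\nu^\lambda). \]
Here $C_\nu^\lambda$ is a bundle over $M_\lambda$ with fiber the variety $\on{Fl}$ of flags $\ell'\subset V\subset\C^{k+1}$. Let $\partial\in\End^*(Gs)$ be induced by $\eta\circ\eps:p_2s_2\to\one_{\mu'}\to p_2s_2$. The algebra $\End^*(s')=H^*(C_{\mu'}^\lambda)$ acts on $H$ by pull-back, since it is generated by $A_\lambda$ and the Chern classes of $V$. The operator $\partial$ is linear over this algebra, and by Proposition \ref{prop:filt} \eqref{fd} it sends $1$ to $0$ and $y$ to $1$. So it is push-forward followed by pull-back for the $\P^1$-bundle that forgets $\ell'$.

The class $y\in A_\mu$ acts on $sp$ from the left and from the right, and $A_\lambda$ acts between the two factors. Hence the $\End^*(sp)$-module generated by $\partial$ contains the $A_\lambda$-span of the operators
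\[ y^i\partial y^j,\qquad 0\le i,j\le k. \]
These operators are independent over $A_\lambda$. Since $H$ is free, it suffices to check this modulo the classes of positive degree in $A_\lambda$, that is, on $H^*(\on{Fl})$. There, $y^i\partial y^j$ is the operator defined by the class $y_1^iy_2^j$ on the fiber product $\on{Fl}\times_{\on{Gr}(2,k+1)}\on{Fl}$. By Poincar\'e duality, a non-zero class on this fiber product defines a non-zero operator. The classes $y_1^iy_2^j$ are independent because the map from the fiber product to $\P^k\times\P^k$ has degree one. Since $\dim\End^*(sp)=(k+1)^2\dim A_\lambda$, the module generated by $\partial$ is free. Lemma \ref{lem:split} gives a summand $sp\sh a$.

The one-morphisms $\one_\mu$ and $sp$ are indecomposable. They are not isomorphic up to shift, since $H^*(M_\mu)$ and $\Hom^*(\one_\mu,sp)\cong H^*(D)$ occupy ranges of degrees of different lengths. By the Krull-Schmidt theorem
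\[ G^tG\cong[k-1]\one_\mu\oplus sp\sh a\oplus Z \]
for some $Z$. Compose with $s$. By Lemma \ref{lem:digon} the left side becomes
\[ [2]G^ts'\cong[2]p_1s_1s\cong[2][k]s=([k-1]+[k+1])s. \]
The right side becomes $([k-1]+q^a[k+1])s\oplus Zs$. Hence $a=0$ and $Zs=0$.

If $k=r$ then $s=0$, and these conclusions are trivial. In both cases $\Hom^*(\one_\mu,Z)=0$ by the dimension formula of Lemma \ref{lem:rung}.
\end{proof}

It remains to show that $Z=0$. For $k=2$ this uses the exact triangle.

\begin{proposition}\label{prop:square} {\rm (The first square relation)}
If $k=2$, then $G^tG\cong\one_\mu\oplus sp$.
\end{proposition}

\begin{proof}
Lift the decomposition of Lemma \ref{lem:summands} to $\cK$ and pass to $\cF$. It suffices to show that $\End(Z)=0$. Orient all correspondences, so that the Floer groups are $\Z/2$-graded. The group $\Hom(\one_\mu,G^tG)=\End(G)$ lies in a single parity. So does $\Hom(sp,G^tG)=\End(Gs)$, since the isomorphism $Gs\cong s'\oplus s'$ is given by elements of the even group $\End(s_2)$. We may therefore take the decomposition to be homogeneous. By Lemma \ref{lem:summands}, adjunction and duality, there are no non-zero morphisms in either direction between $Z$ and $\one_\mu$, or between $Z$ and $sp$.

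\vskip .1in\noindent{\em Step 1: The algebra $\End(Z)$ is even.}
Let $T_1,T_2$ be the positive half twists of the first two and the last two of the three markings of $\nu$. Let $\sigma:M_\mu\to M_{\mu'}$ be the half twist whose cable is $T_1T_2$. By \eqref{eq:fork} and \eqref{eq:absorb},
\[ p_1T_2s_1\cong p_1T_1T_2s_1\cong p_1s_2\sigma=G^t\sigma. \]
For words $X,Y$ we have $\Hom(X,p_1Ys_1)=\Hom(s_1Xp_1,Y)$. So the triangle for $T_2$ gives an exact sequence
\[ \Hom(X,G^t\sigma)\to\Hom(X,G^tG)\to\Hom(X,p_1s_1). \]
It is natural in $X$, and so also holds for $X=Z$. In that case the last term vanishes, since $p_1s_1\cong\one_\mu\oplus\one_\mu$ in $\cF$. Thus the inclusion $Z\to G^tG$ factors through $G^t\sigma$ by homogeneous maps, and $Z$ is a homogeneous summand of $G^t\sigma$. The endomorphism algebra of $G^t\sigma$ is even by Lemma \ref{lem:rung}.

\vskip .1in\noindent{\em Step 2: The Euler characteristic of $\End(Z)$ is zero.}
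A word $X:M_\mu\to M_\mu$ has a class $\on{cl}(X)$ in the middle-dimensional integral homology of $M_\mu\times M_\mu$. Up to a sign depending on $X$, it is the convolution of the fundamental classes of the components. Counting generators with signs gives $\chi(\Hom(X,Y))=\on{cl}(X)\cdot\on{cl}(Y)$.

A convolution is supported on the set-theoretic composition. A point $(U,V)$ of $M_{\mu'}$ with $U\not\perp V$ has a single preimage in $G$, given by $\ell=V\cap U^\perp$. If $U\perp V$, all preimages map to one fiber of $D\to M_\lambda$. So $\on{cl}(G^tG)$ is supported on the union of the diagonal and $D\times_{M_\lambda}D$. These two connected Lagrangians meet along $D$, which has codimension four in each. Hence $\on{cl}(G^tG)$ is an integer combination of $\on{cl}(\one_\mu)$ and $\on{cl}(sp)$.

Euler characteristics involving $Z$ are computed by the class
\[ z=\on{cl}(G^tG)\pm\on{cl}(\one_\mu)\pm\on{cl}(sp), \]
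where the signs are determined by the parities of the summands. This class is a combination of $\on{cl}(\one_\mu)$ and $\on{cl}(sp)$, and it is orthogonal to both. So $\chi(\End(Z))=z\cdot z=0$. With Step 1 this gives $\End(Z)=0$.
\end{proof}

The same proof applies with the order of the three markings reversed.

\subsection{The Schur relations}

Let $\Bbbk$ be the fraction field of $\Z[q^a:a\in\R]$. The Hecke algebra $\mathcal H$ over $\Bbbk$ has generators $b_1,\dots,b_{N-1}$ and relations
\begin{gather*}
b_i^2=[2]b_i,\qquad b_ib_j=b_jb_i\quad(|i-j|>1),\\
b_ib_{i+1}b_i-b_i=b_{i+1}b_ib_{i+1}-b_{i+1}.
\end{gather*}
For a tuple $\lambda$ of non-negative integers with sum $N$, let $e_\lambda$ be the idempotent in the corresponding parabolic subalgebra on which the generators of that subalgebra act by $[2]$.

\begin{definition}\hfill
\begin{enumerate}
\item {\rm (Schur category)} The category $\cS$ has these tuples as objects, and $e_\mu\mathcal He_\lambda$ as the morphisms from $\lambda$ to $\mu$. If $\nu$ refines $\lambda$, the split $\lambda\to\nu$ is $e_\lambda$ and the merge $\nu\to\lambda$ is $([\lambda]!/[\nu]!)e_\lambda$.
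\item {\rm (Rungs)} Let $(a,b)$ be the entries in positions $i,i+1$. In $\cS$ or in $\cK$, define the {\em rungs} as a split followed by a merge:
\begin{align*}
E_i^{(c)}&:(a,b)\to(a,c,b-c)\to(a+c,b-c),\\
F_i^{(c)}&:(a,b)\to(a-c,c,b)\to(a-c,b+c).
\end{align*}
They are zero if an entry is negative. Put $E_i=E_i^{(1)}$ and $F_i=F_i^{(1)}$. A {\em ladder web} is a composition of rungs.
\end{enumerate}
\end{definition}

The category $\cS$ is the idempotented form of the $q$-Schur algebras, and the rungs satisfy the relations of the quantum group in it \cite{blm,ckm}. In particular, on an object $\lambda$,
\begin{equation}\label{eq:qg}
\begin{gathered}
E_iF_i-F_iE_i=[\lambda_i-\lambda_{i+1}],\qquad E_iF_j=F_jE_i\quad(i\ne j),\\
E_i^c=[c]!E_i^{(c)},\qquad F_i^c=[c]!F_i^{(c)}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:schur} {\rm (Web relations)}
Every linear relation in $\cS$ between words in merges and splits holds in the split Grothendieck groups of $\cG$. In particular the relations \eqref{eq:qg}, arranged so that all coefficients are non-negative, hold as isomorphisms in $\cG$, $\cK$ and $\cF$.
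\end{theorem}

\begin{proof}
The Grothendieck groups are free, so we may extend scalars to $\Bbbk$. Let $B_i$ be the word on $M_{(1^N)}$ that merges and splits the markings $i,i+1$. The classes $[B_i]$ satisfy the Hecke relations. The first two follow from Lemma \ref{lem:digon} and \eqref{eq:far}. By Proposition \ref{prop:square} and its reversed version, both sides of the third are the class of the word that merges and splits three markings. So $b_i\mapsto[B_i]$ defines a homomorphism $\rho$ on $\mathcal H$.

For $X:M_\lambda\to M_\mu$ put $\iota[X]=[s_\mu Xp_\lambda]/[\lambda]!$. By Lemma \ref{lem:digon}, $\iota$ is injective and respects composition. Consider the statement
\begin{equation}\label{eq:claim}
[s_\lambda p_\lambda]=[\lambda]!\,\rho(e_\lambda).
\end{equation}
If it holds for $\lambda$, then $\iota$ sends each split out of $\lambda$, and each merge into $\lambda$, to the image under $\rho$ of the same morphism of $\cS$. So any relation in $\cS$ whose words pass only through tuples satisfying \eqref{eq:claim} holds in $\cG$. It remains to prove \eqref{eq:claim}, which we do by induction on the largest entry. By \eqref{eq:far} both sides are products over the entries of $\lambda$, so we may suppose that only one entry exceeds one. If this entry is two, the statement is the definition of $\rho$.

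Suppose that \eqref{eq:claim} holds when all entries are at most $k$, where $k\ge2$. Use the notation \eqref{eq:tuples}, with all other entries equal to one. In $\cS$ the first relation in \eqref{eq:qg} reads
\begin{equation}\label{eq:sq}
G^tG-[k-1]\one_\mu=sp.
\end{equation}
We claim that \eqref{eq:sq} holds in $\cG$. If $k>r$ both sides vanish. Otherwise, by Lemma \ref{lem:summands}, the left side is the class of $Y=sp\oplus Z$. In $\cS$ the square of the left side is $[k+1]$ times itself. This relation only involves entries at most $k$, so by induction $YY\cong[k+1]Y$. The class of $Y$ is a combination of classes of words equal to their transposes. So adjunction gives
\begin{align*}
\dim\End^*(Y)&=\dim\Hom^*(\one_\mu,YY)=(k+1)\dim\Hom^*(\one_\mu,Y)\\
&=(k+1)\dim H^*(D)=\dim\End^*(sp).
\end{align*}
Hence $Z=0$, which proves the claim. Applying $\iota$ to \eqref{eq:sq}, and using the inductive hypothesis on its left side, gives $[s_\lambda p_\lambda]/[k]!=[k+1]\rho(e_\lambda)$. This is \eqref{eq:claim}.
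\end{proof}

\section{Action of the categorified quantum group}\label{sec:act}

In this section we pass from isomorphisms between words to relations between Floer classes, and prove Theorem \ref{thm:howe}.

\subsection{Rigidity}

Let $\alpha_i=e_i-e_{i+1}\in\Z^m$ be the simple roots of $\fsl_m$, and let $\cU=\cU(\fsl_m)$ be the two-category of Khovanov-Lauda \cite{kl}. Its definition involves a choice of non-zero scalars, and over $\F$ there is only one choice. We use the following result of Cautis \cite[Theorem 2.2, Corollary 1.3 and the remarks following them]{rigid}, which builds on Cautis-Lauda \cite{cl}. It is stated there over an arbitrary field. We apply it only for odd $m$, when the Cartan form remains non-degenerate modulo two.

\begin{theorem}\label{thm:cautis} {\rm (Rigidity of categorical actions, \cite{rigid})}
Consider a graded, additive, idempotent complete, $\F$-linear two-category with objects indexed by weights $\lambda$. Suppose given one-morphisms $E_i,F_i$ that change the weight by $\alpha_i,-\alpha_i$. Suppose also given, for each $\lambda$, a linear map from the root lattice tensored with $\F$ to the degree two endomorphisms of $\one_\lambda$. Assume the following, where $d=\langle\lambda,\alpha_i\rangle$.
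\begin{enumerate}
\item\label{r1} Spaces of two-morphisms are finite-dimensional. Each non-zero $\one_\lambda$ has no endomorphisms of negative degree, and only scalars in degree zero.
\item\label{r2} The right and left adjoints of $E_i\one_\lambda$ are $F_i\sh{d+1}$ and $F_i\sh{-d-1}$.
\item\label{r3} If $d\ge0$ then $E_iF_i\one_\lambda\cong F_iE_i\one_\lambda\oplus[d]\one_\lambda$. If $d\le0$ then $F_iE_i\one_\lambda\cong E_iF_i\one_\lambda\oplus[-d]\one_\lambda$. If $i\ne j$ then $E_iF_j\cong F_jE_i$.
\item\label{r4} If $d\ge2$, inserting $\theta$ between the two factors of $E_iF_i\one_\lambda$ gives a map whose rank on the $d$ shifted copies of $\one_\lambda$ is $d-1$ if $\langle\theta,\alpha_i\rangle\ne0$, and zero otherwise. The analogous statement holds for $F_iE_i\one_\lambda$ if $d\le-2$.
\item\label{r5} Only finitely many $\one_\lambda$ are non-zero. If $i\neq j$ and $\one_{\lambda+\alpha_i},\one_{\lambda+\alpha_j}$ are non-zero, then so are $\one_\lambda$ and $\one_{\lambda+\alpha_i+\alpha_j}$.
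\end{enumerate}
Then the $E_i,F_i$ are the images of the generators under a graded two-functor from $\cU$.
\end{theorem}

We apply this theorem to $\cK$ rather than $\cG$, so that the relations hold in Floer cohomology itself.

\begin{proposition}\label{prop:action} {\rm (The two-functor)}
There is a graded two-functor $\Phi:\cU\to\cK$ that sends each $\lambda\in\Z^m$ with sum $N$ to $M_\lambda$, and sends $E_i,F_i$ to the rungs.
\end{proposition}

\begin{proof}
After appending a zero entry we may assume that $m$ is odd. For $\theta=(\theta_1,\dots,\theta_m)$ in the root lattice modulo two, choose an element of $\Hom^{\le2}(\one_\lambda,\one_\lambda)$, depending linearly on $\theta$, with leading term $\sum_j\theta_jc_1(W_j)$.

Conditions \eqref{r1} and \eqref{r2} follow from Proposition \ref{prop:filt}, since $\delta_\lambda-\delta_{\lambda+\alpha_i}=2d+2$. Condition \eqref{r3} is Theorem \ref{thm:schur}. By Lemma \ref{lem:space}, $\one_\lambda\ne0$ exactly when all entries lie in $[0,r]$, which gives \eqref{r5}.

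We check \eqref{r4} for $d\ge2$; the other case is symmetric. The rank may be computed in $\cG$. Composition pairs $\Hom^*(\one_\lambda,E_iF_i)$ with $\Hom^*(E_iF_i,\one_\lambda)$, with values in $A_\lambda/A_\lambda^{>0}=\F$. Let $Q$ be the quotient of the first space by the kernel of this pairing. Its dimension is the number of summands of $E_iF_i\one_\lambda$ that are shifts of $\one_\lambda$, and the rank in \eqref{r4} is the rank of the induced map on $Q$.

By \eqref{r2}, \eqref{r3} and descending induction on $d$, the algebra $\End^*(E_i\one_\lambda)$ vanishes in negative degrees. So all morphisms between $\one_\lambda$ and $F_iE_i\one_\lambda$, in either direction, have degree at least $d+1$. Hence no shift of $\one_\lambda$ is a summand of $F_iE_i\one_\lambda$, and $\dim Q=d$.

Let $(a,b)=(\lambda_i,\lambda_{i+1})$, so that $d=a-b$. Write $E_iF_i=p_1s_2p_2s_1$, where $p_1$ and $p_2$ merge the first two and the last two entries of $(a-1,1,b)$. Let $x$ be the first Chern class of the middle line, acting between $p_2$ and $s_1$. Let $\eta:\one_\lambda\to E_iF_i$ and $\eps:E_iF_i\to\one_\lambda$ be the adjunction maps. By Proposition \ref{prop:filt} \eqref{fd} and Lemma \ref{lem:merge}, the composite $\one\to s_2p_2\to\one$ is the Euler class of the bundle of homomorphisms from the middle line to the subspace of dimension $b$. On a fiber $\P^{a-1}$ of $p_1$ this class restricts to $x^b$. Using Proposition \ref{prop:filt} \eqref{fd} again,
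\[ \eps\circ x^j\circ\eta\equiv\int_{\P^{a-1}}x^{j+b}\pmod{A_\lambda^{>0}}. \]
This is non-zero exactly when $j=d-1$. So $\eta,x\eta,\dots,x^{d-1}\eta$ is a basis of $Q$, and the nilpotent operator $x$ has rank $d-1$ on $Q$.

The rung $F_i$ subtracts $x$ from $c_1(W_i)$ and adds it to $c_1(W_{i+1})$. So inserting $\theta$ gives $\langle\theta,\alpha_i\rangle x$ plus the action of a class of degree two in $A_\lambda$. The latter acts by zero on $Q$. This proves \eqref{r4}, and Theorem \ref{thm:cautis} applies.
\end{proof}

\subsection{Closed webs}

Let $\overline\cU$ be the idempotent completion of the quotient of $\cU$ by the weights having an entry outside $[0,r]$. Then $\Phi$ descends to $\overline\cU$. By Theorem \ref{thm:schur} it sends the divided powers $E_i^{(c)},F_i^{(c)}$ to the corresponding rungs, up to isomorphism.

Let $\lambda_0=(r^n,0^{m-n})$, so that $M_{\lambda_0}$ is a point. A ladder web is {\em closed} if it starts and ends at $\lambda_0$. Let $R$ be the graded endomorphism algebra of $\one_{\lambda_0}$ in $\overline\cU$. It is commutative and generated by bubbles of positive degree \cite{kl}. Since $\End(\one_{\rm pt})=\F$, the two-functor defines a ring homomorphism
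\[ \psi:R\to\F, \]
which need not vanish in positive degrees. For a one-morphism $w:\lambda_0\to\lambda_0$ of $\overline\cU$, let $\cV(w)$ be the graded $R$-module of two-morphisms of all degrees from $\one_{\lambda_0}$ to $w$. Put $HF(w)=\Hom(\one_{\rm pt},\Phi(w))$.

\begin{proposition}\label{prop:web} {\rm (Floer cohomology of closed webs)}
The module $\cV(w)$ is free, and $\Phi$ induces an isomorphism
\[ \cV(w)\otimes_{R,\psi}\F\cong HF(w), \]
natural for all two-morphisms of $\overline\cU$. The Poincar\'e polynomial of the level filtration on $HF(w)$ is the graded rank of $\cV(w)$.
\end{proposition}

\begin{proof}
The map is natural because $\Phi$ is a two-functor. In $\overline\cU$ we have $E_i\one_{\lambda_0}=0$ for all $i$. Moving each $E_i$ to the right by the commutation relations shows that $w$ is isomorphic to a direct sum of shifts of $\one_{\lambda_0}$. All the claims are additive in $w$, and they hold for shifts of $\one_{\lambda_0}$.
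\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:howe}]
Compose $\Phi$ with the two-functor $\cK\to\cF$. The graded rank of $\cV(w)$ is the scalar by which $w$ acts on a highest weight vector of weight $\lambda_0$. By skew Howe duality \cite{ckm}, this scalar is the $\fsl_r$ evaluation of the web.
\end{proof}

\section{The spectral sequence}\label{sec:ss}

In this section we compare the two cubes of resolutions and prove Theorem \ref{thm:main}.

\subsection{The Khovanov-Rozansky complex}\label{ss:kr}

Let $K$ be the closure of a braid $\beta$ with strands colored $k_1,\dots,k_n$, and put $c=k_1!\cdots k_n!$. Let $\tilde\beta$ be the cable in which a strand of color $k$ is replaced by $k$ strands of color one. In the uncolored case $c=1$ and $\tilde\beta=\beta$.

Take $m$ large. Using zero entries, any sequence of merges and splits may be written as a ladder web. Starting from $\lambda_0$, split the last entry $r$ into $(k_1,r-k_1)$. Move $k_1$ to the left past the other entries $r$, by rungs $(r,k_1)\to(k_1,r)$. Repeat with the remaining entries $r$ and with $k_2,\dots,k_n$. The result is a ladder presentation $u_0$ of nested cups, ending at
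\[ (k_1,\dots,k_n,r-k_n,\dots,r-k_1). \]
Let $u$ be $u_0$ followed by the split of the first $n$ entries into ones, and let $u^t$ be the reflected ladder.

Replace each crossing of $\tilde\beta$, between positions $i$ and $i+1$, by the two-term complex
\begin{equation}\label{eq:cross}
F_iE_i\to\one\sh1\quad\text{(positive)},\qquad\one\sh{-1}\to F_iE_i\quad\text{(negative)}.
\end{equation}
The maps are the adjunction maps of $\overline\cU$. Compose these complexes, compose the result with $u$ and $u^t$, and apply $\cV$. This gives a complex $\mathsf C$ of graded free $R$-modules.

In the uncolored case the cohomology of $\mathsf C/R^{>0}\mathsf C$ is $KR_r(K)$, up to an overall shift. This is the description of Khovanov-Rozansky homology by Cautis \cite{clasp} and Queffelec-Rose \cite{qr}. The latter work over $\Z$, and we use the reduction of their complex modulo two. In the colored theory \cite{wu,qr}, vertices slide through crossings up to homotopy equivalence, and digons decompose as in Lemma \ref{lem:digon}. So in general, forgetting shifts,
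\begin{equation}\label{eq:krc}
H(\mathsf C/R^{>0}\mathsf C)\cong KR_r(K)^{\oplus c}.
\end{equation}
The opposite convention in \eqref{eq:cross} replaces $KR_r(K)$ by the homology of the mirror image, which is its dual.

\subsection{The Floer complex}

\begin{lemma}\label{lem:cone} {\rm (The maps in the triangle)}
In the situation of Theorem \ref{thm:tri}, and forgetting gradings, $T$ is isomorphic to the cone of $\eps:B\to\one_M$, and $T^{-1}$ is isomorphic to the cone of $\eta:\one_M\to B$.
\end{lemma}

\begin{proof}
The algebra $\End(s)$ is commutative. Indeed, by Proposition \ref{prop:filt} \eqref{fd} it is generated by one element together with the image of the quantum cohomology of the base of $C$, and this image is central.

By adjunction, the first map in the triangle is $\eps\circ(ap)$ for some $a\in\End(s)$. By \eqref{eq:absorb}, the long exact sequence for $X=sp$ reads
\[ \dots\to\Hom(s,sps)\to\End(s)\to\End(s)\to\cdots. \]
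By Lemma \ref{lem:digon} the first term has twice the dimension of $\End(s)$. So the first map is onto, and the identity of $s$ factors through the endomorphism $aps$ of $sps$. Under the isomorphism $sps\cong s\oplus s$ induced by $ps\cong\one\oplus\one$, this endomorphism is $a\oplus a$. Thus $a$ generates the unit ideal and is invertible. This proves the first claim.

The symplectomorphism $1\times T^{-1}$ of $M^-\times M$ preserves $B$. It takes the triangle to one of the form $B\to T^{-1}\to\one_M\to B$, whose last map is $(a'p)\circ\eta$ for some $a'\in\End(s)$. The same count of dimensions shows that the induced map $\End(s)\to\Hom(s,sps)$ is injective. This map kills the annihilator of $a'$, so $a'$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A marking of color $r$ has trivial holonomy. So the split $r\to(k,r-k)$ is the correspondence of a cup. The rung $(r,k)\to(k,r)$ is a cup followed by a cancelling cap, and is isomorphic to the diagonal \cite[Lemma 3.24]{ww}. Hence $\Phi(u_0)$ is isomorphic in $\cF$ to the Lagrangian $L$ of nested cups. Let $s$ be the split of the first $n$ entries into ones, and put $p=s^t$ and $L'=sL\cong\Phi(u)$. By \eqref{eq:fork} and Lemma \ref{lem:digon},
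\begin{equation}\label{eq:hfc}
HF(L',\tilde\beta L')\cong HF(L,ps\beta L)\cong HF_r(K)^{\oplus c}.
\end{equation}

Let $M$ be the target of $L'$. Ma'u-Wehrheim-Woodward \cite{mww} construct an $A_\infty$ functor from $\GFuk(M,M)$ to the category of $A_\infty$ endofunctors of the generalized Fukaya category of $M$. It induces the horizontal composition of $\cF$ on cohomology. As in \cite[Section 4.2]{ww}, we work with a fixed disk invariant, here that of $L'$. It is preserved by the words $B$ and by graphs of symplectomorphisms. By Lemma \ref{lem:cone}, each crossing acts on twisted complexes as the cone of a natural transformation, in the appropriate direction, between the functors of $B$ and of the diagonal.

Apply these cones successively to $L'$. The result is a twisted complex isomorphic to $\tilde\beta L'$, with one term $B_vL'$ for each resolution $v$ of $\tilde\beta$. Here $B_v$ has a factor $B$ or $\one$ for each crossing. Let $h(v)$ be the cohomological degree of $v$ in the cube \eqref{eq:cross}. By induction on the number of crossings, the differential strictly increases $h$. Its components that increase $h$ by one represent the maps $\eps$ or $\eta$ at a single crossing, since all higher terms of the functors and natural transformations increase $h$ by at least two. Applying $CF(L',-)$ gives a complex filtered by $h$ that computes \eqref{eq:hfc}. The first page of its spectral sequence is
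\[ E_1=\bigoplus_vHF(L',B_vL')=\bigoplus_v\Hom(\one_{\rm pt},L'^tB_vL'), \]
with differential given by the maps $\eps,\eta$.

On a weight with entries $(1,1)$ in positions $i,i+1$, we have $\Phi(F_iE_i)=B$. The maps in \eqref{eq:cross} are sent by $\Phi$ to elements of $\Hom^{\le1}(B,\one)$ and $\Hom^{\le1}(\one,B)$. These elements are non-zero, since they are adjunction maps for a non-zero one-morphism. Both spaces are isomorphic to $H^0(C)=\F$, so the elements are $\eps$ and $\eta$. Proposition \ref{prop:web} now gives an isomorphism of complexes
\begin{equation}\label{eq:e1}
E_1\cong\mathsf C\otimes_{R,\psi}\F.
\end{equation}

By homological perturbation, the group \eqref{eq:hfc} is the cohomology of a differential $D_1+D_2+\cdots$ on $E_1$. Here $D_j$ increases $h$ by $j$, and $D_1$ is the differential of \eqref{eq:e1}. Choose a homogeneous $R$-basis of $\mathsf C$, and write $\deg$ for the quantum degree of a basis element. Then $D_1$ is the differential of $\mathsf C/R^{>0}\mathsf C$ plus terms that strictly decrease $\deg$. Choose an integer $t$ larger than the difference of any two values of $\deg$, and filter by $th-\deg$. The differential of $\mathsf C/R^{>0}\mathsf C$ increases this function by exactly $t$, and all other terms increase it by more. So page $t+1$ of the resulting spectral sequence is \eqref{eq:krc}. The complex is finite-dimensional, so the spectral sequence converges to \eqref{eq:hfc}.
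\end{proof}

\begin{remark} {\rm (The deformation)}
By \eqref{eq:e1}, the second page of the spectral sequence of the cube is the deformation of $\fsl_r$ homology determined by $\psi$. Deformations of this kind are studied in \cite{rw}. The homomorphism $\psi$ records the contributions of holomorphic quilts of positive area, and we have not computed it. We also do not claim that the later pages are link invariants.
\end{remark}

\begin{thebibliography}{99}

\bibitem{as} M. Abouzaid and I. Smith. Khovanov homology from Floer cohomology. {\em J. Amer. Math. Soc.} 32 (2019).

\bibitem{adlsz} M. Aganagic, I. Danilenko, Y. Li, V. Shende and P. Zhou. Quiver Hecke algebras from Floer homology in Coulomb branches. Preprint, 2024.

\bibitem{amm} A. Alekseev, A. Malkin and E. Meinrenken. Lie group valued moment maps. {\em J. Differential Geom.} 48 (1998).

\bibitem{ahm} A. Alishahi, K. Hendricks and C. Y. Mak. Symmetries of symplectic Khovanov-Rozansky homology. arXiv:2611.23437.

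\bibitem{beauville} A. Beauville. Sur la cohomologie de certains espaces de modules de fibr\'es vectoriels. In {\em Geometry and analysis (Bombay, 1992)}, 1995.

\bibitem{blm} A. Beilinson, G. Lusztig and R. MacPherson. A geometric setting for the quantum deformation of $GL_n$. {\em Duke Math. J.} 61 (1990).

\bibitem{bc:pearl} P. Biran and O. Cornea. Rigidity and uniruling for Lagrangian submanifolds. {\em Geom. Topol.} 13 (2009).

\bibitem{bc:cob} P. Biran and O. Cornea. Lagrangian cobordism and Fukaya categories. {\em Geom. Funct. Anal.} 24 (2014).

\bibitem{rigid} S. Cautis. Rigidity in higher representation theory. arXiv:1409.0827.

\bibitem{clasp} S. Cautis. Clasp technology to knot homology via the affine Grassmannian. {\em Math. Ann.} 363 (2015).

\bibitem{ckl} S. Cautis, J. Kamnitzer and A. Licata. Categorical geometric skew Howe duality. {\em Invent. Math.} 180 (2010).

\bibitem{ckm} S. Cautis, J. Kamnitzer and S. Morrison. Webs and quantum skew Howe duality. {\em Math. Ann.} 360 (2014).

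\bibitem{cl} S. Cautis and A. Lauda. Implicit structure in 2-representations of quantum groups. {\em Selecta Math.} 21 (2015).

\bibitem{ds} A. Daemi and C. Scaduto. On symplectic aspects of $SU(2)$ character varieties for punctured surfaces. arXiv:2609.28907.

\bibitem{grant} J. Grant. The moduli problem of Lobb and Zentner and the coloured $\fsl(N)$ graph invariant. arXiv:1212.4511.

\bibitem{hhhk} M. Hedden, C. Herald, M. Hogancamp and P. Kirk. The Fukaya category of the pillowcase, traceless character varieties, and Khovanov cohomology. arXiv:1808.06957.

\bibitem{kl} M. Khovanov and A. Lauda. A categorification of quantum $\fsl(n)$. {\em Quantum Topol.} 1 (2010).

\bibitem{kr} M. Khovanov and L. Rozansky. Matrix factorizations and link homology. {\em Fund. Math.} 199 (2008).

\bibitem{km:knot} P. Kronheimer and T. Mrowka. Knot homology groups from instantons. {\em J. Topol.} 4 (2011).

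\bibitem{km:unknot} P. Kronheimer and T. Mrowka. Khovanov homology is an unknot-detector. {\em Publ. Math. IH\'ES} 113 (2011).

\bibitem{km:filt} P. Kronheimer and T. Mrowka. Filtrations on instanton homology. {\em Quantum Topol.} 5 (2014).

\bibitem{lqr} A. Lauda, H. Queffelec and D. Rose. Khovanov homology is a skew Howe 2-representation of categorified quantum $\fsl_m$. {\em Algebr. Geom. Topol.} 15 (2015).

\bibitem{lz} A. Lobb and R. Zentner. The quantum $\fsl(N)$ graph invariant and a moduli space. arXiv:1204.5372.

\bibitem{mw} C. Y. Mak and W. Wu. Dehn twist exact sequences through Lagrangian cobordism. {\em Compos. Math.} 154 (2018). Numbering as in arXiv:1509.08028.

\bibitem{man} C. Manolescu. Link homology theories from symplectic geometry. {\em Adv. Math.} 211 (2007).

\bibitem{mww} S. Ma'u, K. Wehrheim and C. Woodward. $A_\infty$ functors for Lagrangian correspondences. {\em Selecta Math.} 24 (2018).

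\bibitem{ms} V. Mehta and C. Seshadri. Moduli of vector bundles on curves with parabolic structures. {\em Math. Ann.} 248 (1980).

\bibitem{moy} H. Murakami, T. Ohtsuki and S. Yamada. Homfly polynomial via an invariant of colored plane graphs. {\em Enseign. Math.} 44 (1998).

\bibitem{oh} Y.-G. Oh. Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings. {\em Int. Math. Res. Not.} (1996).

\bibitem{os} P. Ozsv\'ath and Z. Szab\'o. On the Heegaard Floer homology of branched double-covers. {\em Adv. Math.} 194 (2005).

\bibitem{perutz} T. Perutz. A symplectic Gysin sequence. Preprint, 2008.

\bibitem{qr} H. Queffelec and D. Rose. The $\fsl_n$ foam 2-category: a combinatorial formulation of Khovanov-Rozansky homology via categorical skew Howe duality. {\em Adv. Math.} 302 (2016).

\bibitem{rez} R. Rezazadegan. Pseudoholomorphic quilts and Khovanov homology. Preprint, 2009.

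\bibitem{rw} D. Rose and P. Wedrich. Deformations of colored $\fsl_N$ link homologies via foams. {\em Geom. Topol.} 20 (2016).

\bibitem{seidel} P. Seidel. Graded Lagrangian submanifolds. {\em Bull. Soc. Math. France} 128 (2000).

\bibitem{ss} P. Seidel and I. Smith. A link invariant from the symplectic geometry of nilpotent slices. {\em Duke Math. J.} 134 (2006).

\bibitem{wang} J. Wang. Colored $\fsl(N)$ homology and $SU(N)$ representations. arXiv:2211.08409.

\bibitem{ww} K. Wehrheim and C. Woodward. Floer field theory for tangles. arXiv:1503.07615, revised version.

\bibitem{ww:ex} K. Wehrheim and C. Woodward. Exact triangle for fibered Dehn twists. {\em Res. Math. Sci.} 3 (2016).

\bibitem{ww:func} K. Wehrheim and C. Woodward. Functoriality for Lagrangian correspondences in Floer theory. {\em Quantum Topol.} 1 (2010).

\bibitem{ww:isom} K. Wehrheim and C. Woodward. Floer cohomology and geometric composition of Lagrangian correspondences. {\em Adv. Math.} 230 (2012).

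\bibitem{ww:quilts} K. Wehrheim and C. Woodward. Pseudoholomorphic quilts. {\em J. Symplectic Geom.} 13 (2015).

\bibitem{wu} H. Wu. A colored $\fsl(N)$ homology for links in $S^3$. {\em Dissertationes Math.} 499 (2014).

\end{thebibliography}

\end{document}
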